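# Bourgain's discrete restriction conjecture for eigenvalues with small radical

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bourgain conjectured in 1993 that a Laplace eigenfunction on $\mathbb T^d$ with eigenvalue $4\pi^2N$ satisfies $\|f\|_{2d/(d-2)}\lesssim_\varepsilon N^\varepsilon\|f\|_2$. We prove this in dimensions $3$, $4$ and $5$ whenever the product of the primes dividing $N$ is $N^{o(1)}$. We also prove it in dimension $6$ when, in addition, none of these primes is $1$ modulo $4$. In every dimension we obtain the sharp critical estimate with the $\ell^p$ norm of the coefficients. This gives explicit examples of Demeter's tight decoupling on every sphere $\mathbb S^{d-1}$, $d\ge3$. The proof uses the fact that a sphere is a cone at the primes dividing its squared radius.

## 1. Introduction

Let $d\ge3$, $e(t)=e^{2\pi it}$ and $S_N=\{\gamma\in\mathbb Z^d:|\gamma|^2=N\}$. The eigenfunctions of the Laplacian on $\mathbb T^d$ are the sums

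$$f(x)=\sum_{\gamma\in S_N}c_\gamma e(\gamma\cdot x).$$

Bourgain's discrete restriction conjecture [B] states that

$$\|f\|_p\lesssim_\varepsilon N^\varepsilon\Big(1+N^{\frac{d-2}{4}-\frac d{2p}}\Big)\|f\|_2,\qquad 2\le p\le\infty. \tag{1}$$

Since $|S_N|\lesssim_\varepsilon N^{(d-2)/2+\varepsilon}$, the whole conjecture follows from the critical case $p=\frac{2d}{d-2}$ by Hölder's inequality.

### Previous results

Bourgain and Demeter [BD1, BD2] proved (1) for $p\le\frac{2(d+1)}{d-1}$, and for $p\ge\frac{2(d-1)}{d-3}$ when $d\ge4$. These are the best known ranges. Pezzi [P] removed the factor $N^\varepsilon$ for $d\ge5$ and $p>\frac{2d}{d-4}$.

For $d=3$ the critical exponent is $6$ and the known range is $p\le4$. Jing and Wu [JW] obtained the fourth-moment energy bound for arbitrary finite subsets of $\mathbb S^2$.

For $d=4$ the critical estimate is known when all $c_\gamma=1$ [BD3]. For a general $A\subset S_N$, the best additive energy bound is Mudgal's $N^\varepsilon|A|^{7/3-c}$, with a small $c>0$ [M]. The conjecture predicts $N^\varepsilon|A|^2$.

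Demeter [D] identifies the critical case of (1) as an instance of *tight decoupling*: square root cancellation for the largest possible number of frequencies. He notes that the four-dimensional constant-coefficient result is the only deterministic example he knows on a hypersurface. Random examples are constructed in [D] and [DJR].

To my knowledge, the critical case of (1) was not known in any dimension for any sequence of eigenspaces whose dimensions grow like a power of $N$.

### Results

We treat all rational flat tori. Let $Q$ be a positive definite quadratic form in $d$ variables with integer coefficients, and now put $S_N=\{\gamma\in\mathbb Z^d:Q(\gamma)=N\}$. Write $\operatorname{rad}(N)$ for the product of the primes dividing $N$.

Call a prime $\ell$ **admissible** if $Q$ does not vanish identically on any three-dimensional subspace of $\mathbb Q_\ell^d$. Every prime is admissible when $d\le5$. For the sum of six squares, every prime $\ell\not\equiv1\pmod 4$ is admissible. Indeed, an isotropic three-dimensional subspace would make the form split, and comparing determinants would make $-1$ a square in $\mathbb Q_\ell$.

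**Theorem 1.** *Let $d\ge3$, $p=\frac{2d}{d-2}$ and $\varepsilon>0$. There is $C=C(Q,\varepsilon)$ such that the following hold for every $N\ge1$ and every $f=\sum_{\gamma\in S_N}c_\gamma e(\gamma\cdot x)$.*

*(i) If every prime factor of $N$ is admissible, and in particular if $d\le5$, then*

$$\|f\|_{L^p(\mathbb T^d)}\le3^d\operatorname{rad}(N)^C N^\varepsilon\,\|c\|_2 .$$

*(ii) In all cases,*

$$\|f\|_{L^p(\mathbb T^d)}\le3^d\operatorname{rad}(N)^C N^\varepsilon\,\big(N^{\frac{d-2}2}\big)^{\frac12-\frac1p}\|c\|_p .$$

**Corollary 2.** *Along any sequence with $\operatorname{rad}(N)=N^{o(1)}$, conjecture (1) holds for all $p$ in dimensions $3$, $4$ and $5$. It also holds in dimension $6$ if the integers $N$ have no prime factor congruent to $1$ modulo $4$.*

Examples of such sequences are $N=N_0m^k$ with $N_0,m$ fixed, and $N=k!$. For these $N$ and every $A\subset S_N$, we obtain the conjectured energy bounds:

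$$\#\{(\gamma_i)\in A^6:\gamma_1+\gamma_2+\gamma_3=\gamma_4+\gamma_5+\gamma_6\}\lesssim_\varepsilon N^\varepsilon|A|^3\qquad(d=3),$$

$$\#\{(\gamma_i)\in A^4:\gamma_1+\gamma_2=\gamma_3+\gamma_4\}\lesssim_\varepsilon N^\varepsilon|A|^2\qquad(d=4).$$

For $R=3^k$, the classical formulas for sums of squares [Gr] give $|S_{R^2}|\asymp R^{d-2}$ in every dimension $d\ge3$. Rescaling Theorem 1 therefore gives explicit tight decoupling with an $R^\varepsilon$ loss.

**Corollary 3.** *Let $d\ge3$, $p=\frac{2d}{d-2}$, $R=3^k$ and $\mathcal P_R=\mathbb S^{d-1}\cap R^{-1}\mathbb Z^d$. Then $|\mathcal P_R|\asymp R^{2d/p}$, and*

$$\frac1{R^d}\int_{[0,R]^d}\Big|\sum_{\xi\in\mathcal P_R}a_\xi e(\xi\cdot x)\Big|^pdx\lesssim_\varepsilon R^\varepsilon\|a\|_2^p .$$

*This holds for arbitrary coefficients when $d\le6$, and for coefficients of modulus one in every dimension.*

The peak at $x=0$ shows that $p$ cannot be increased.

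We do not prove the conjecture for all $N$. Theorem 1 gives nothing new when $N$ is prime, for example. On the standard torus with $d\ge7$, we obtain only part (ii).

### Method and credit

Over $\mathbb R$, decoupling for the sphere stops at $\frac{2(d+1)}{d-1}$. Bourgain's exponent $\frac{2d}{d-2}$ is instead the decoupling exponent of a *cone* in $d$ variables.

If $\ell^k\mid N$, then $S_N$ lies on the cone $Q\equiv0\pmod{\ell^k}$. We decouple this cone at every prime dividing $N$. In each resulting piece, all differences satisfy $N\mid Q(\gamma-\gamma')$. Since $Q$ is positive definite, a piece has at most $3^d$ points.

The main difficulty is that an $\ell$-adic cone can contain planes, and these obstruct the usual $\ell^2$ decoupling. Proposition 6 isolates the obstruction for every quadratic form. Theorem 7(c) removes it at admissible primes by a greedy selection of null lines.

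Several tools are adapted from earlier work:

- the broad–narrow method of [BG];
- the iteration of [BD2];
- Guth's proof [Gu] of the multilinear Kakeya inequality of [BCT];
- the Pramanik–Seeger passage from paraboloids to cones [PS].

Parts (a) and (b) of Theorem 7 are $\ell$-adic analogues of results in [BD2] and [BD4]. The real counterpart of part (c) for surfaces is due to Guth, Maldague and Oh [GMO]. For non-archimedean decoupling see [L]. The papers [LY] and [XZ] apply such methods to circles, using an auxiliary prime at which the circle stays curved. We prove all the decoupling estimates that we use.

## 2. Forms and waves

Fix a prime $\ell$. **All constants and parameters below are independent of $\ell$.** Since $\ell\ge2$, numerical factors can be absorbed into powers of $\ell$.

Write $\operatorname{ord}$ for the $\ell$-adic valuation. For a vector, it is the minimum over the coordinates. A vector is primitive if its valuation is zero.

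### 2.1. Quadratic forms

Let $q$ be a quadratic form on $\mathbb Z_\ell^n$ with coefficients in $\mathbb Z_\ell$, and put

$$\langle\xi,\zeta\rangle=q(\xi+\zeta)-q(\xi)-q(\zeta)=\xi\cdot B\zeta .$$

For an integer $\Delta\ge0$, call $q$ **$\Delta$-regular** if $\operatorname{ord}\det B\le\Delta$. Call $q$ **maximal** if it is not $\mathbb Z_\ell$-valued on any strictly larger lattice. A **null vector** is a primitive $v$ with $q(v)=0$.

**Lemma 4.** *Let $q$ be $\Delta$-regular.*

*(a) Suppose $u$ is primitive and $\operatorname{ord}q(u)\ge m>2\Delta$. Then there is a null vector $v\equiv u\pmod{\ell^{m-\Delta}}$. In particular, if $q$ has no null vector, then $\operatorname{ord}q(u)\le2\operatorname{ord}u+2\Delta$ for every $u$.*

*(b) Suppose $q$ is maximal and $v$ is null. Then $\mathbb Z_\ell^n$ has a basis starting with $v$ in which*

$$q(\xi)=\xi_1\xi_2+q_0(\xi'),\qquad \langle v,\xi\rangle=\xi_2,\qquad\xi'\in\mathbb Z_\ell^{n-2}. \tag{2}$$

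*The form $q_0$ is maximal and $\Delta$-regular.*

*Proof.* (a) The identity $\operatorname{adj}(B)Bu=(\det B)u$ shows that some coordinate of the gradient $Bu$ has valuation at most $\Delta$. Apply Hensel's lemma in that coordinate.

(b) If $\langle v,\mathbb Z_\ell^n\rangle\subset\ell\mathbb Z_\ell$, then $q$ is integral on $\mathbb Z_\ell^n+\ell^{-1}\mathbb Z_\ell v$, contradicting maximality. So $\langle v,w\rangle=1$ for some $w$. Replacing $w$ by $w-q(w)v$, we may assume $q(w)=0$.

Every $\xi$ is the sum of $\langle\xi,w\rangle v+\langle\xi,v\rangle w$ and an integral vector orthogonal to $v$ and $w$. This gives (2). The determinant changes only by a unit, and a larger integral lattice for $q_0$ would give one for $q$. ∎

We use three kinds of subsets of $\mathbb Z_\ell^n$.

- A **cap** of depth $j$ is a coset of $\ell^j\mathbb Z_\ell^n$. The set of these caps is $\mathcal C_j$.
- A **box** of depth $j$ is a set $\zeta+g\mathbb Z_\ell^n$, where $g$ and $\ell^{2j}g^{-1}$ are integral matrices and $q\circ g=\ell^{2j}q$. Caps are boxes.
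- A **null slab** of depth $j$ and direction $v$ is a set $\{\xi:\langle v,\xi\rangle\equiv c\pmod{\ell^{2j}}\}$, where $v$ is null.

### 2.2. Waves

Let $G$ be a compact abelian group with dual $\Gamma$. All groups and cosets carry probability Haar measure. Let

$$\Phi=(\xi,\eta):\Gamma\to(\mathbb Z/\ell^{2h})^n\times\mathbb Z/\ell^{2h}$$

be an affine map, that is, a homomorphism $\Phi_0$ plus a constant. A **$q$-wave of depth $h$** is a trigonometric polynomial on $G$ all of whose frequencies satisfy $\eta=q(\xi)$. It is also a wave of every smaller depth.

We allow $\Phi$ to be defined only on a coset containing the frequencies. Multiplying by a character and passing to a quotient of $G$ reduces this to the previous situation without changing any norms.

If $E$ is a union of cosets of $\ell^{2h}\mathbb Z_\ell^n$, let $f_E$ be the part of $f$ with $\xi\in E$. Define $A_E$ in the same way for a set $A$ of frequencies.

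For $j\le2h$ and $y\in\mathbb Z_\ell^{n+1}$, define $\iota_j(y)\in G$ by

$$\gamma(\iota_j(y))=e\big(\Phi_0(\gamma)\cdot y/\ell^j\big)\qquad(\gamma\in\Gamma).$$

The images $G_j$ of the maps $\iota_j$ are increasing finite subgroups of $G$. The annihilator of $G_j$ is the kernel of $\Phi_0$ modulo $\ell^j$. Let $\mathbb E_j$ denote averaging over the cosets of $G_j$.

We record four properties.

**(W1) Localization.** For $a\le h$, the restriction of $f$ to a coset of $G_{2a}$ is a wave of depth $a$ on $G_{2a}$. This is because $\Phi$ modulo $\ell^{2a}$ factors through the dual of $G_{2a}$. The pieces of this wave are the restrictions of the corresponding pieces of $f$.

**(W2) Projections.** Let $E$ be a coset of a submodule containing $\ell^{2h}\mathbb Z_\ell^n$. Then $f\mapsto f_E$ is an average of translations with unimodular weights, so it is a contraction on every $L^p$. For disjoint such cosets $E_1,\dots,E_m$ and $p\ge2$,

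$$\Big\|\sum_i f_{E_i}\Big\|_p\le m^{1-2/p}\Big(\sum_i\|f_{E_i}\|_p^p\Big)^{1/p}. \tag{3}$$

To see this, interpolate the map $(g_i)\mapsto\sum_i(g_i)_{E_i}$ between $p=2$ and $p=\infty$.

**(W3) Rescaling.** Let $F=\zeta+g\mathbb Z_\ell^n$ be a box of depth $j\le h$. Then $f_F$ is a wave of depth $h-j$ in the coordinates

$$g^{-1}(\xi-\zeta),\qquad \ell^{-2j}\big(\eta-\langle\xi,\zeta\rangle+q(\zeta)\big)\pmod{\ell^{2h-2j}} .$$

Boxes of depth $h-j$ in the new coordinates are boxes of depth $h$ in the old ones. If $g=\ell^jI$, caps correspond to caps.

**(W4) Invariance and orthogonality.** For $\tau\in\mathcal C_j$, the function $|f_\tau|$ is $G_j$-invariant. For distinct $\tau,\tau'\in\mathcal C_j$, we have $\mathbb E_j(f_\tau\overline{f_{\tau'}})=0$.

If $j\le h$ and $\zeta\in\tau$, then $|f_\tau|$ is also invariant under $\iota_{2j}(-B\zeta,1)$. Indeed, the function

$$q(\xi)-\langle\xi,\zeta\rangle=q(\xi-\zeta)-q(\zeta)$$

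is constant modulo $\ell^{2j}$ on $\tau$.

## 3. Reduction to null slabs

We first prove a multilinear Kakeya inequality.

**Lemma 5.** *Let $n\ge1$ and $j_0\mid j$. Let $w_0,\dots,w_n\in\mathbb Z_\ell^{n+1}$ satisfy $\operatorname{ord}\det(w_0,\dots,w_n)\le\nu$. Suppose $g_i$ is a sum of nonnegative functions on $Y=(\mathbb Z/\ell^j)^{n+1}$, each invariant under translation by some vector congruent to $w_i$ modulo $\ell^{j_0}$. Then*

$$\mathbb E_Y\prod_{i=0}^n g_i^{1/n}\le\ell^{\nu j/j_0}\prod_{i=0}^n(\mathbb E_Yg_i)^{1/n}.$$

*Proof.* Suppose first that $j=j_0$. The $w_i$ generate a subgroup $Y'$ of index at most $\ell^\nu$. Parametrize a coset $X$ of $Y'$ by $y+\sum t_iw_i$. Then $g_i$ is independent of $t_i$, so the Loomis–Whitney inequality gives

$$\mathbb E_X\prod_i g_i^{1/n}\le\prod_i(\mathbb E_Xg_i)^{1/n}.$$

Use $\mathbb E_Xg_0\le\ell^\nu\mathbb E_Yg_0$, average over $X$, and apply Hölder's inequality to the other $n$ factors.

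In general, put $Y_r=\ell^{j-rj_0}Y$, and let $g_i^{(r)}$ be the average of $g_i$ over the cosets of $Y_r$. For $r<j/j_0$, every summand of $g_i^{(r)}$ is invariant under $\ell^{j-(r+1)j_0}w_i$. Apply the first case on each coset of $Y_{r+1}$, modulo $Y_r$. This gives

$$\mathbb E_Y\prod_i(g_i^{(r)})^{1/n}\le\ell^\nu\,\mathbb E_Y\prod_i(g_i^{(r+1)})^{1/n}.$$

Iterate over $0\le r<j/j_0$. ∎

In this section and the next, $p$ is finite and $2\le p\le2+4/n$. There is no upper restriction when $n=0$. Define

$$D_j(f)=\Big(\sum_{\tau\in\mathcal C_j}\|f_\tau\|_p^2\Big)^{1/2},\qquad
\|f\|_{*,a}=\Big(\int_G\max_H\mathbb E_{2a}|f_H|^p\Big)^{1/p}.$$

Here $H$ ranges over the null slabs of depth $a$. If there are none, the maximum is zero.

**Proposition 6.** *Given $n,\Delta$, a number $\delta>0$ and integers $a,L\ge1$, there is $J\ge a$ with the following property. If $q$ is $\Delta$-regular, then every $q$-wave of depth at least $J$ satisfies*

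$$\|f\|_p\le\ell^{-L}\mathcal M+\|f\|_{*,a},\qquad\text{where }\ \mathcal M=\sum_{j=1}^J\ell^{\delta j}D_j(f).$$

*Proof.* We induct on $n$. For $n=0$ we have $D_J(f)=\|f\|_p$, so any $J\ge\max(a,L/\delta)$ works.

Let $n\ge1$ and $f\neq0$. Put $\Delta'=n(2a+2\Delta+2)$. Let $J'$ be supplied by the proposition for the parameters $(n-1,\Delta',\delta,a,L+2)$, and put

$$k=2J',\qquad\nu=nk+\Delta .$$

Choose $j_0\ge k$ with $\delta j_0\ge2\nu+2$. Finally, put $J=2^mj_0$, where $m$ is chosen in Step 3.

**Step 1: a transverse estimate.** Call caps $\kappa_0,\dots,\kappa_n\in\mathcal C_{j_0}$ *transverse* if there are $\zeta_i\in\kappa_i$ with

$$\operatorname{ord}\det(\zeta_1-\zeta_0,\dots,\zeta_n-\zeta_0)\le nk .$$

We claim that in this case

$$\Big\|\prod_{i=0}^n|f_{\kappa_i}|^{1/(n+1)}\Big\|_p\le\ell^{-m}\mathcal M. \tag{4}$$

For $j\ge j_0$, set

$$P_j=\prod_{i=0}^n\Big(\sum_{\tau\in\mathcal C_j,\ \tau\subset\kappa_i}|f_\tau|^2\Big)^{\frac1{2(n+1)}} .$$

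Define $s\ge2$ by $\frac2s=\frac12+\frac1p$, and put $\tilde p=s(n+1)/n$. The hypothesis $p\le2+4/n$ is equivalent to $p\le\tilde p$.

Let $j=2^rj_0$ with $0\le r<m$, and fix a coset $x+G_{2j}$. On this coset put $\alpha_\tau=(\mathbb E_{2j}|f_\tau|^s)^{1/s}$ for $\tau\in\mathcal C_j$, and omit the caps with $\alpha_\tau=0$. Hölder's inequality gives

$$\Big(\sum_{\tau\subset\kappa_i}|f_\tau|^2\Big)^{s/2}\le\Big(\sum_{\tau\subset\kappa_i}\alpha_\tau^2\Big)^{s/2-1}g_i,\qquad
g_i=\sum_{\tau\subset\kappa_i}\alpha_\tau^{2-s}|f_\tau|^s .$$

By (W4), the functions $y\mapsto g_i(x+\iota_{2j}y)$ are defined modulo $\ell^j$. They satisfy the hypotheses of Lemma 5 with $w_i=(-B\zeta_i,1)$, and their means are $\sum_{\tau\subset\kappa_i}\alpha_\tau^2$. Hence

$$(\mathbb E_{2j}P_j^p)^{1/p}\le(\mathbb E_{2j}P_j^{\tilde p})^{1/\tilde p}\le\ell^{\nu j/j_0}\prod_i\Big(\sum_{\tau\subset\kappa_i}\alpha_\tau^2\Big)^{\frac1{2(n+1)}}. \tag{5}$$

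The choice of $s$ gives $\alpha_\tau^2\le(\mathbb E_{2j}|f_\tau|^2)^{1/2}(\mathbb E_{2j}|f_\tau|^p)^{1/p}$. By Cauchy–Schwarz and the orthogonality in (W4), the product in (5) is at most $P_{2j}^{1/2}W^{1/2}$, where

$$W=\Big(\sum_{\tau\in\mathcal C_j}(\mathbb E_{2j}|f_\tau|^p)^{2/p}\Big)^{1/2}.$$

Minkowski's inequality gives $\|W\|_p\le D_j(f)\le\ell^{-\delta j}\mathcal M$. Put $x_r=\|P_{2^rj_0}\|_p/\mathcal M$. Taking $L^p$ norms in (5) and using Cauchy–Schwarz yields

$$x_r\le\ell^{2^r(\nu-\delta j_0/2)}x_{r+1}^{1/2}\le\ell^{-2^r}x_{r+1}^{1/2}.$$

Also $x_m\le D_J(f)/\mathcal M\le1$. Thus $x_0\le\ell^{-m}$, which is (4).

**Step 2: broad and narrow cosets.** Let $X$ be a coset of $G_k$. For each $\sigma\in\mathcal C_k$, the function $|f_\sigma|$ has a constant value $c_\sigma$ on $X$. Let $c^*=\max_\sigma c_\sigma$, and call $\sigma$ *significant* if $c_\sigma\ge\ell^{-nk-L-2}c^*$.

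Choose a point in each significant cap. Let $E$ be the module generated by the differences between these points and a fixed one of them.

If $E\supset\ell^{k-1}\mathbb Z_\ell^n$, call $X$ *broad*. By Nakayama's lemma, $n$ of the differences form a basis of $E$. They remain a basis after perturbations in $\ell^k\mathbb Z_\ell^n\subset\ell E$. So there are significant caps $\sigma_0,\dots,\sigma_n$ such that every choice of caps $\kappa_i\subset\sigma_i$ of depth $j_0$ is transverse.

Otherwise call $X$ *narrow*. By the Smith normal form, there is a basis of $\mathbb Z_\ell^n$ in which all significant caps lie in a set

$$S=\{\xi:\xi_n\equiv c\pmod{\ell^k}\}.$$

**Step 3: broad cosets.** On a broad coset, choose $\kappa_i\subset\sigma_i$ to maximize $|f_{\kappa_i}|$. Then

$$|f|\le\ell^{nk}c^*\le\ell^{2nk+L+2+nj_0}\prod_i|f_{\kappa_i}|^{1/(n+1)}.$$

There are at most $\ell^{n(n+1)j_0}$ possible tuples. Take $m=2nk+2L+4+n(n+2)j_0$. By (4), the broad cosets contribute at most $\ell^{-L-2}\mathcal M$ to $\|f\|_p$.

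**Step 4: narrow cosets.** On a narrow coset, $|f|\le|f_S|+\ell^{-L-2}c^*$. Since $\|c^*\|_p\le D_k(f)$, the second term contributes at most $\ell^{-L-2}\mathcal M$. We claim that

$$\|f_S\|_{L^p(X)}\le\ell^{-L-2}\sum_{j=1}^{J'}\ell^{\delta j}\Big(\sum_{\tau\in\mathcal C_j}\|f_\tau\|_{L^p(X)}^2\Big)^{1/2}+\Big(\mathbb E_X\max_H\mathbb E_{2a}|f_H|^p\Big)^{1/p}. \tag{6}$$

Let $q'$ be the restriction of $q$ to $U=\{\xi_n=0\}$.

*Suppose $q'$ is not $\Delta'$-regular.* By the Smith normal form, some primitive $u\in U$ satisfies

$$\langle u,U\rangle\subset\ell^{2a+2\Delta+2}\mathbb Z_\ell .$$

Since $2q(u)=\langle u,u\rangle$, Lemma 4(a) gives a null vector $v\equiv u\pmod{\ell^{2a}}$. As $k\ge2a$, the set $S$ lies in a null slab $H$ of depth $a$ and direction $v$. By (W1) and (W2), $\|f_S\|_{L^p(X)}\le\|f_H\|_{L^p(X)}$. This proves (6) in this case.

*Suppose $q'$ is $\Delta'$-regular.* Write $\xi=(\bar\xi,\xi_n)$. The function $\lambda(\bar\xi)=q(\bar\xi,c)-q'(\bar\xi)$ is affine. On $X$, the function $f_S$ is therefore a $q'$-wave of depth $J'$ in the coordinates $(\bar\xi,\eta-\lambda(\bar\xi))$. Apply the induction hypothesis to it.

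Its cap pieces are the functions $f_{S\cap\tau}$, and $\|f_{S\cap\tau}\|_{L^p(X)}\le\|f_\tau\|_{L^p(X)}$. This gives the first term of (6).

A null vector of $q'$ is a null vector of $q$. So the slab pieces have the form $f_{S\cap H}$, with $H$ a null slab for $q$ of depth $a$. Let $Z\subset G_k$ be the image under $\iota_k$ of the $n$-th coordinate axis. Then $|f_{S\cap H}|$ is $Z$-invariant, and

$$|f_{S\cap H}(x)|\le\mathbb E_{z\in Z}|f_H(x+z)|.$$

The averaging subgroup for the $q'$-wave is $\iota_{2a}(\{y_n=0\})$. By $Z$-invariance, averaging $|f_{S\cap H}|^p$ over it is the same as applying $\mathbb E_{2a}$. Jensen's inequality gives

$$\max_H\mathbb E_{2a}|f_{S\cap H}|^p(x)\le\mathbb E_{z\in Z}\max_H\mathbb E_{2a}|f_H|^p(x+z).$$

Averaging over $X$ gives the second term of (6).

Finally, take the $L^p$ norm of (6) over the narrow cosets and apply Minkowski's inequality. Together with the earlier contributions, this gives

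$$\|f\|_p\le3\ell^{-L-2}\mathcal M+\|f\|_{*,a}.$$

Since $3\le\ell^2$, the proof is complete. ∎

## 4. Estimates for paraboloids

For a finite set $A\subset\Gamma$ and $r\in\{2,p\}$, let $\Lambda_r(A)$ be the best constant in

$$\Big\|\sum_{\gamma\in A}c_\gamma\gamma\Big\|_p\le\Lambda_r(A)\|c\|_r .$$

This constant is monotone in $A$, is subadditive under unions, and is at most $|A|$. Put $\theta=\frac12-\frac1p$.

**Theorem 7.** *Let $q$ be maximal and $\Delta$-regular, and let $\varepsilon>0$. There is $C=C(n,p,\Delta,\varepsilon)$ such that the following hold at every depth $h$.*

*(a) If $q$ has no null vector, then every $q$-wave satisfies*

$$\|f\|_p\le\ell^{C+\varepsilon h}D_h(f).$$

*(b) Every $q$-wave satisfies*

$$\|f\|_p\le\ell^{C+\varepsilon h}\,\ell^{nh\theta}\Big(\sum_{\tau\in\mathcal C_h}\|f_\tau\|_p^p\Big)^{1/p}.$$

*(c) Suppose $q$ does not vanish identically on any plane in $\mathbb Q_\ell^n$. If $\eta=q(\xi)$ on the finite set $A$, then*

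$$\Lambda_2(A)\le\ell^{C+\varepsilon h}\max_F\Lambda_2(A_F),$$

*where $F$ ranges over the boxes of depth $h$.*

*Proof.* The case $n=0$ is trivial. We induct on $n$, and for fixed $n$ on $h$. Let $M$ denote the right side of the assertion being proved. In (c), let $f$ have frequencies in $A$ and $\|f\|_2=1$. In all three cases we must show that $\|f\|_p\le M$.

We will choose $J$ independently of $C$, and then set $C=nJ$. For $h\le J$, the assertions follow from the triangle inequality over caps.

Let $h>J$. Rescaling and the induction hypothesis give

$$D_j(f)\le\ell^{-\varepsilon j}M\qquad(1\le j\le h). \tag{7}$$

In case (b), this follows by Hölder's inequality from the stronger consequence

$$\ell^{nj\theta}\Big(\sum_{\tau\in\mathcal C_j}\|f_\tau\|_p^p\Big)^{1/p}\le\ell^{-\varepsilon j}M. \tag{8}$$

In case (c), it follows by orthogonality from the stronger consequence

$$\Lambda_2(A_F)\le\ell^{-\varepsilon j}M\qquad\text{for every box $F$ of depth $j$}. \tag{9}$$

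Use Proposition 6 with $\delta=\varepsilon/2$ and with $L$ so large that $2^{-L}\sum_{j\ge1}2^{-\varepsilon j/2}\le\frac12$. By (7), it suffices to find $a$, independent of $C$ and $h$, such that

$$\|f\|_{*,a}\le M/2\qquad\text{whenever }h\ge a. \tag{10}$$

The proposition then determines $J$. If there are no null vectors, (10) is trivial. This proves (a), and we may now assume that null vectors exist.

Let $H$ be a null slab of depth $j$ and direction $v$. In the coordinates (2), it is $\{\xi_2\equiv c\pmod{\ell^{2j}}\}$. For any wave $g$ of depth at least $j$, the piece $g_H$ is a $q_0$-wave of depth $j$ in the coordinates $(\xi',\eta-c\xi_1)$. Its caps correspond to the cosets $F\subset H$ of

$$\mathbb Z_\ell\times\ell^{2j}\mathbb Z_\ell\times\ell^j\mathbb Z_\ell^{n-2}.$$

These cosets are boxes of depth $j$. We call them the *boxes of $H$*.

**Proof of (b).** Let $X$ be a coset of $G_{2a}$, and let $H$ have depth $a$. Apply (b) in dimension $n-2$, with $\varepsilon/2$, to $f_H$ on $X$. Each box of $H$ is the union of $\ell^a$ sets $\sigma\cap H$ with $\sigma\in\mathcal C_a$. Applying (3) and then the contraction in (W2) gives

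$$\|f_H\|_{L^p(X)}\le\ell^{C_1+\varepsilon a/2}\,\ell^{(n-2)a\theta}\,\ell^{2a\theta}\Big(\sum_{\sigma\in\mathcal C_a}\|f_\sigma\|_{L^p(X)}^p\Big)^{1/p},$$

where $C_1$ is the lower-dimensional constant. The right side does not depend on $H$. By (8), $\|f\|_{*,a}\le\ell^{C_1-\varepsilon a/2}M$. This gives (10) for large $a$.

**Proof of (c).** The form $q_0$ has no null vector, since such a vector and $v$ would span a plane on which $q$ vanishes. Part (a) in dimension $n-2$ therefore gives, for a slab $H$ of depth $j$,

$$\|g_H\|_p\le\ell^{C_1+\varepsilon j/2}\Big(\sum_{F\text{ box of }H}\|g_F\|_p^2\Big)^{1/2}. \tag{11}$$

This holds on $G$ and on each coset of $G_{2j}$. Choose an integer $t\ge1$ with $\varepsilon t/2\ge C_1+2$. We will take $a$ much larger than $t$.

*Directions.* Call null vectors $v,v'$ *close* if $v'$ is congruent to a unit multiple of $v$ modulo $\ell^{2t}$. This is an equivalence relation, and close vectors define the same slabs of depth $t$. We claim that

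$$\operatorname{ord}\langle v,v'\rangle<4t+2\Delta\qquad\text{if $v$ and $v'$ are not close}. \tag{12}$$

Write $v'=(x_1,x_2,x')$ in the coordinates (2), so that $q_0(x')=-x_1x_2$. If $\operatorname{ord}x_2\ge4t+2\Delta$, then Lemma 4(a) gives $\operatorname{ord}x'\ge2t$. Thus $x_1$ is a unit and $v'\equiv x_1v\pmod{\ell^{2t}}$. This proves (12).

*Greedy selection.* Identify $\mathcal C_a$ with $(\mathbb Z/\ell^a)^n$. A *null line* is a set of caps $\{\sigma+uv:u\in\mathbb Z/\ell^a\}$, where $v$ is null.

Put $w_\sigma=\|f_\sigma\|_2^2$, so that $\sum w_\sigma=1$. Let $f^0$ be the sum of the $f_\sigma$ with $w_\sigma\le\ell^{-2na}$. By (9),

$$\|f^0\|_p\le\ell^{-\varepsilon a}M. \tag{13}$$

Partition the remaining caps into the classes

$$\Theta_i=\{\sigma:\ell^{-i-1}<w_\sigma\le\ell^{-i}\},\qquad0\le i<2na.$$

Then $|\Theta_i|\le\ell^{i+1}$.

Within each $\Theta_i$, repeatedly choose a null line containing the largest number of remaining caps. Remove those caps, and assign the line to each of them. Write $v_\sigma$ for the direction of the line assigned to $\sigma$.

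For $0\le s\le a$, let $\Theta_{i,s}$ consist of the caps removed at steps that remove at least $\ell^s$ and fewer than $\ell^{s+1}$ caps. Then:

- (G1) At most $\ell^{i+1-s}$ lines are assigned to caps in $\Theta_{i,s}$.
- (G2) Every null line contains fewer than $\ell^{s+1}$ caps of $\Theta_{i,s}$.

Property (G2) follows from maximality at the first step that contributes to $\Theta_{i,s}$.

For a closeness class $V$, define

$$f^V=\sum_{v_\sigma\in V}f_\sigma,\qquad
f^{i,s,V}=\sum_{\sigma\in\Theta_{i,s},\ v_\sigma\notin V}f_\sigma .$$

If $H$ has depth $a$ and direction $v\in V$, then

$$f_H=(f^0)_H+(f^V)_H+\sum_{i,s}(f^{i,s,V})_H. \tag{14}$$

We estimate the contribution of each term to $\|f\|_{*,a}$. Below, $X$ is a coset of $G_{2a}$. By (W2) and (13), the first term contributes at most $\ell^{-\varepsilon a}M$.

*The parallel term.* Let $H^+\supset H$ be the slab of depth $t$ and direction $v$. By (W2),

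$$\|(f^V)_H\|_{L^p(X)}\le\|(f^V)_{H^+}\|_{L^p(X)}.$$

As $V$ and its slabs $H^+$ vary, the functions $(f^V)_{H^+}$ have disjoint sets of frequencies. Bound the maximum over them by an $\ell^p$ sum, and apply (11) and (9) at depth $t$. The contribution is at most

$$\Big(\sum_{V,H^+}\|(f^V)_{H^+}\|_p^p\Big)^{1/p}\le\ell^{C_1-\varepsilon t/2}M\Big(\sum_{V,H^+}\|(f^V)_{H^+}\|_2^p\Big)^{1/p}\le\frac M4 .$$

*The transverse terms.* Fix $i$ and $s$. By (12), an assigned line with direction outside $V$ contains at most $\ell^{4t+2\Delta}$ caps that meet $H$. By (G1), at most $\ell^{i+1-s+4t+2\Delta}$ caps of $f^{i,s,V}$ meet $H$.

Each of these caps meets exactly one box $F$ of $H$. Let $m_F$ be the number that meet $F$. All the caps meeting $F$ lie on one null line, so (G2) gives $m_F<\ell^{s+1}$. Hence

$$\sum_Fm_F^2\le\ell^{\,i+2+4t+2\Delta}.$$

Apply (11) on $X$, then (3) within each box, and then Hölder's inequality over the boxes. We obtain

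$$\begin{aligned}
\|(f^{i,s,V})_H\|_{L^p(X)}
&\le\ell^{C_1+\varepsilon a/2}\Big(\sum_Fm_F^2\Big)^{\theta}\Big(\sum_{\sigma\in\Theta_i}\|f_{\sigma\cap H}\|_{L^p(X)}^p\Big)^{1/p}\\
&\le\ell^{C_1+1+2t+\Delta+\varepsilon a/2}\,\ell^{i\theta}\Big(\sum_{\sigma\in\Theta_i}\|f_\sigma\|_{L^p(X)}^p\Big)^{1/p}.
\end{aligned}$$

The last expression depends on neither $H$ nor $V$. By (9),

$$\Big(\sum_{\sigma\in\Theta_i}\|f_\sigma\|_p^p\Big)^{1/p}\le\ell^{-\varepsilon a}M\Big(\sum_{\sigma\in\Theta_i}w_\sigma^{p/2}\Big)^{1/p}\le\ell^{-\varepsilon a-i\theta}M .$$

Summing the contributions in (14) gives

$$\|f\|_{*,a}\le\Big(\ell^{-\varepsilon a}+\frac14+2na(a+1)\,\ell^{C_1+1+2t+\Delta-\varepsilon a/2}\Big)M .$$

For large $a$ this is at most $M/2$, uniformly in $\ell\ge2$. This proves (10) and the theorem. ∎

## 5. From the cone to the sphere

Return to the form $Q$ on $\mathbb Z^d$. Put $n=d-2$ and $p=2+4/n=\frac{2d}{d-2}$. We treat two cases together:

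$$(r,\beta)=(2,0)\quad\text{with $\ell$ admissible},\qquad\qquad (r,\beta)=(p,n\theta/2)\quad\text{with $\ell$ arbitrary}.$$

Call a set $A'\subset\mathbb Z^d$ **$m$-flat** if $m\mid Q(\gamma-\gamma')$ for all $\gamma,\gamma'\in A'$.

**Proposition 8.** *For every $\varepsilon>0$ there is $C=C(Q,\varepsilon)$ with the following property. If $A\subset\mathbb Z^d$ is finite and $Q\equiv0\pmod{\ell^k}$ on $A$, then*

$$\Lambda_r(A)\le\ell^{C+(\beta+2\varepsilon)k}\max\big\{\Lambda_r(A'):A'\subset A\text{ is $\ell^k$-flat}\big\}.$$

*Proof.* The determinant of the Hessian of $Q$ is a fixed nonzero integer. So $Q$ is $\Delta$-regular at every prime, for some $\Delta=\Delta(Q)$.

Suppose $Q$ has no null vector over $\mathbb Z_\ell$. Lemma 4(a) gives $\operatorname{ord}\gamma\ge\lceil k/2\rceil-\Delta$ on $A$. Thus $A$ meets at most $\ell^{d\Delta}$ classes modulo $\ell^{\lceil k/2\rceil}$. Each class is $\ell^k$-flat, and the result follows.

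Now suppose $Q$ has a null vector. Enlarge $\mathbb Z_\ell^d$ to a maximal lattice on which $Q$ is integral. This is possible because each enlargement lowers the valuation of the determinant, which remains nonnegative. Lemma 4(b) gives linear coordinates $(\rho,\xi,\eta)$, integral on $\mathbb Z^d$, in which $Q$ becomes

$$\mathcal Q(\rho,\xi,\eta)=q(\xi)-\rho\eta .$$

Here $q$ is maximal and $\Delta$-regular on $\mathbb Z_\ell^n$. If $\ell$ is admissible, then $q$ does not vanish on any plane.

Use Theorem 7(c) when $r=2$, and Theorem 7(b) when $r=p$. Fix $h\ge1$ so large that the constant $C$ in that theorem is at most $\varepsilon h$. For any set $A'$ lying on the paraboloid at depth $h$, we then have

$$\Lambda_r(A')\le\ell^{2h(\beta+\varepsilon)}\max_{F\text{ box of depth }h}\Lambda_r(A'_F). \tag{15}$$

For $0\le k'\le k$, define a *chart of level $k'$* on $A'\subset A$ to be an affine map $\Psi=(\rho,\xi,\eta):\mathbb Z^d\to\mathbb Q_\ell^d$ with the following properties on $A'$:

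1. The map $\Psi$ is integral, and $\rho$ is a unit that is constant modulo $\ell^{2h}$.
2. We have $\mathcal Q(\Psi(\gamma))\equiv0\pmod{\ell^{k'}}$.
3. We have $Q(\gamma-\gamma')\equiv\ell^{k-k'}\mathcal Q\big(\Psi(\gamma)-\Psi(\gamma')\big)\pmod{\ell^k}$.

**Initial charts.** Split $A$ according to $w=\min(\operatorname{ord}\rho,k)$. For $w<k$, use the coordinates $(\ell^{-w}\rho,\xi,\ell^w\eta)$. For $w=k$, use $(1,\xi,0)$. Split again according to the first coordinate modulo $\ell^{2h}$. This produces at most $(k+1)\ell^{2h}$ sets, each with a chart of level $k$.

**Lowering the level.** Suppose $A'$ has a chart of level $k'\ge2h$, with $\rho\equiv\rho_0\pmod{\ell^{2h}}$. Then

$$\rho_0\eta\equiv q(\xi)\pmod{\ell^{2h}}\qquad\text{on }A'.$$

So (15) applies with the coordinates $(\xi,\rho_0\eta)$, defined on the coset where $\Psi$ is integral.

Write a box of depth $h$ as $F=\rho_0\zeta+g\mathbb Z_\ell^n$, and define the linear map

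$$T(\rho,\xi,\eta)=\Big(\rho,\ \ g^{-1}(\xi-\rho\zeta),\ \ \ell^{-2h}\big(\eta-\langle\xi,\zeta\rangle+\rho\,q(\zeta)\big)\Big).$$

Direct expansion gives

$$\mathcal Q\circ T=\ell^{-2h}\mathcal Q. \tag{16}$$

We check that $T\Psi$ is integral on $A'_F$. Its first coordinate is unchanged. Its second coordinate is integral because $\xi-\rho_0\zeta\in g\mathbb Z_\ell^n$ and

$$(\rho-\rho_0)\zeta\in\ell^{2h}\mathbb Z_\ell^n\subset g\mathbb Z_\ell^n.$$

By (16), $\mathcal Q(T\Psi)$ is integral. Since $\rho$ is a unit, the third coordinate is integral too.

Thus $T\Psi$ is a chart of level $k'-2h$ on $A'_F$. Because $T$ preserves $\rho$, the splitting by $\rho$ never has to be repeated.

**Conclusion.** After $\lfloor k/2h\rfloor$ steps, the level is less than $2h$. Split each remaining set according to $\Psi$ modulo $\ell^{2h}$. There are at most $\ell^{2hd}$ classes, and each is $\ell^k$-flat by property 3. The total loss is at most

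$$(k+1)\,\ell^{2h(d+1)}\,\ell^{(\beta+\varepsilon)k}\le\ell^{C+(\beta+2\varepsilon)k}.\qquad∎$$

**Proof of Theorem 1.** Apply Proposition 8 successively for each prime power $\ell^k$ exactly dividing $N$, starting with $A=S_N$. Flatness passes to subsets, so

$$\Lambda_r(S_N)\le\operatorname{rad}(N)^CN^{\beta+2\varepsilon}\max\big\{\Lambda_r(A'):A'\subset S_N\text{ is $N$-flat}\big\}.$$

Distinct points of an $N$-flat set satisfy $Q(\gamma-\gamma')\ge N$, because $Q$ is positive definite. In the norm $Q^{1/2}$, the open balls of radius $\sqrt N/2$ about these points are disjoint. They lie in the ball of radius $3\sqrt N/2$ about the origin. Therefore

$$\Lambda_r(A')\le|A'|\le3^d.$$

The case $r=2$ gives (i). For $r=p$ we have $N^\beta=(N^{(d-2)/2})^{1/2-1/p}$, which gives (ii). Replacing $\varepsilon$ by $\varepsilon/2$ completes the proof. ∎
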